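\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\E}{\mathcal E}
\newcommand{\G}{\mathcal G}
\newcommand{\U}{\mathcal U}
\newcommand{\ep}{\varepsilon}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Homeo}{\operatorname{Homeo}}
\newcommand{\hocolim}{\operatorname*{hocolim}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title[Pontryagin classes and gauge theory]{Pontryagin classes and gauge
theory.\\ Lipschitz foliations of codimension four}
\author{Claude}
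\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The rational Pontryagin classes of topological foliations of codimension
four are algebraically independent. We show that a transverse Lipschitz
structure forces infinitely many relations among them. Every Pontryagin
class of the normal microbundle is then a polynomial in classes of degree
four, and also a universal polynomial in $p_1$, $p_2$ and the square of the
Euler class. The relations come from the fixed points of a circle action on
a moduli space of charge one $SU(3)$ instantons over a family of Lipschitz
$4$-spheres. As an application, the inclusion of the discrete group of
bi-Lipschitz homeomorphisms of $S^4$ into the group of all homeomorphisms
has infinite-dimensional cokernel in rational homology.
\end{abstract}

\maketitle

\section{Introduction}

Rohlin's theorem is a restriction on the first Pontryagin class which
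smooth $4$-manifolds obey and topological ones do not. Casson's invariant
showed that such restrictions can be recovered by counting connections.
Ruberman and Saveliev \cite{RS} carried this out in gauge theory, reading
the Rohlin invariant of a homology $3$-torus off the non-free orbits of a
group action on a moduli space. One would like to know how much of the
tangent bundle can be reconstructed in this way. The question is sharpest
in the Lipschitz category. There the tangent bundle is only a microbundle,
and outside dimension four a Lipschitz structure carries no more
information than the topology \cite{Su}. Yet in dimension four the
instanton moduli spaces still exist, as Donaldson and Sullivan \cite{DS}
discovered. They used them to find topological $4$-manifolds without
Lipschitz structures, the obstruction being the intersection form.

In this paper we show that instantons also constrain the tangent
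microbundle itself, in infinitely many degrees. For comparison, an oriented
$4$-plane bundle has $p_2=e^2$ and $p_k=0$ for $k\ge3$. Weiss \cite{W}
found that relations of this kind fail for topological Euclidean bundles of
large rank. Galatius and Randal-Williams \cite{GRW} proved that already in
rank four the rational classes $p_1,p_2,\ldots$ are algebraically
independent. By the Mather--Thurston theorem \cite{McD}, they stay
independent for normal bundles of topological foliations.

Here is the setting. A \emph{Lipschitz foliation of codimension four} on a
topological manifold $N$ is an atlas of charts in $\R^n\times\R^4$ whose
transition maps locally have the form $(u,y)\mapsto(h(u,y),\gamma(y))$,
with $\gamma$ bi-Lipschitz and orientation preserving. Flat bundles whose
holonomy acts on an oriented $4$-manifold by such maps are examples. The
local leaf spaces form the \emph{normal microbundle} $\nu$. It has an Euler
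class $e$, Pontryagin classes $p_k$, and a total Hirzebruch class
$L(\nu)=\sum L_k(p_1,\ldots,p_k)$. All cohomology is rational. We write
\[
L(q,q')=\sum_k L_k(q,q',0,0,\ldots),
\]
so that an oriented $4$-plane bundle has Hirzebruch class $L(p_1,e^2)$.

\begin{theorem}\label{T:main}
For every Lipschitz foliation of codimension four on $N$, there are classes
$q_+,q_-\in H^4(N;\Q)$ such that
\[
L(\nu)=\tfrac12\bigl(L(q_+,e^2)+L(q_-,e^2)\bigr).
\]
\end{theorem}

\begin{corollary}\label{C:relations}
Every $p_k(\nu)$ lies in the subring generated by $H^4(N;\Q)$. For $k\ge3$,
the class $p_k$ is a universal polynomial in $p_1$, $p_2$ and $e^2$,
divisible by $e^2-p_2$.
\end{corollary}

These relations resemble Bott's vanishing theorem, but there is no normal
vector bundle here to which Chern--Weil theory could be applied.

Let $\Gamma$ be the group of orientation preserving bi-Lipschitz
homeomorphisms of $S^4$. We give both $\Gamma$ and $\Homeo^+(S^4)$ the
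discrete topology.

\begin{corollary}\label{C:groups}
The map $H_*(\Gamma;\Q)\to H_*(\Homeo^+(S^4);\Q)$ has infinite-dimensional
cokernel.
\end{corollary}

Two questions are left open. We expect that $q_+=q_-$, which would give
precisely the relations of a $4$-plane bundle. This amounts to a
Gauss--Bonnet theorem for Lipschitz families, which we have not proved and
do not use. Also, our argument is rational, so it does not address the
Kirby--Siebenmann class.

The proof runs as follows. An acyclicity argument reduces the theorem to
flat $S^4$-bundles. For these, the Hirzebruch class is a sum of two terms,
one for each orientation, which govern the indices of the operators $d^+$
and $d^-$. The operator $d^+$, coupled to the fundamental representation of
a charge one $SU(2)$ instanton, describes its deformations into an $SU(3)$
instanton. We realize the $SU(2)$ instantons of a fixed small size as the
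fixed points of a circle action on a compact $SU(3)$ moduli space.
Localization then forces the Segre classes of that index to vanish, and
this determines each term from its component of degree four.

The analysis follows \cite{DS}. Reconstructing a $4$-manifold from
concentrated instantons is an idea of Taubes and Donaldson, see \cite{DK}.
Baraglia \cite{Ba} used it in smooth families to compute tautological
classes. Extracting relations from the fixed loci of a circle action on a
larger moduli space is modeled on the $PU(2)$ monopole program of
Pidstrigach--Tyurin and Feehan--Leness \cite{FL}. The reduction to sphere
bundles adapts arguments of Mather \cite{Ma} and Segal \cite{Se}.

\section{Connections on Lipschitz spheres}\label{S:analysis}

This section collects the analytic facts that we need. They are family
versions of results in \cite{DS}, and the Lipschitz hypothesis allows short
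proofs.

\subsection{The bundles}

Let $B$ be a closed connected oriented smooth manifold, and let
$\pi:E\to B$ be a flat $S^4$-bundle with holonomy in $\Gamma$. Thus $E$ has
finitely many charts $B_i\times S^4$ with locally constant transition maps
in $\Gamma$. Let $\tau$ be the vertical tangent microbundle and $e$ its
Euler class. We usually omit $\pi^*$ from the notation.

Since $\pi_!e=2$, the Leray--Hirsch theorem applies. Completing the square,
we find $x\in H^4(E)$ and $\xi\in H^8(B)$ with
\[
H^*(E)=H^*(B)[x]/(x^2-\xi),\qquad \pi_!x=1.
\]
The diagonal of $E\times_BE$ is dual to $x\otimes1+1\otimes x$, so $e=2x$.

Choose a smooth partition of unity $\rho_i$ on $B$, and give the fiber
$E_b$ the metric $g_b=\sum\rho_i(b)g_i$, where $g_i$ is the round metric of
the $i$-th chart. In any one chart, $g_b$ is a measurable metric, uniformly
equivalent to the round one, and smooth in $b$ with values in $L^\infty$.
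Its anti-self-dual forms are the graph of a measurable bundle map
$\mu_b:\Lambda^-\to\Lambda^+$ between the round summands. There is a
constant $\kappa<1$ such that $|\mu_b|\le\kappa$ in all charts. We identify
the self-dual part of $\omega$ for $g_b$ with $\omega^+-\mu_b\,\omega^-$.

\subsection{The elliptic complex}

\begin{lemma}\label{L:meyers}
If $r>2$ is close enough to $2$, then for all measurable $\mu$ with
$|\mu|\le\kappa$ the operator $d^+-\mu d^-$ is an isomorphism from the
coexact $W^{1,r}$ one-forms on $S^4$ to $L^r(\Lambda^+)$. Its inverse is
bounded independently of $\mu$.
\end{lemma}

\begin{proof}
This is standard for $\mu=0$. The operator $T=d^-(d^+)^{-1}$ is an isometry
in $L^2$, by Stokes' theorem, and is bounded in $L^4$. By interpolation its
norm in $L^r$ is less than $1/\kappa$ for $r$ near $2$. Now
$d^+-\mu d^-=(1-\mu T)d^+$.
\end{proof}

Fix such an $r<3$ and put $r^*=4r/(4-r)>4$. For a Hermitian bundle $V$ over
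a fiber, with Lipschitz transition functions, let
\[
\E^0=W^{1,r^*},\qquad \E^1=\{a\in L^{r^*}:da\in L^r\},\qquad
\E^+=L^r(\Lambda^+_{g_b})
\]
be the indicated spaces of $V$-valued forms of degrees $0$, $1$ and $2$. We
use connections with local forms in $\E^1$, and gauge transformations in
$W^{1,r^*}\subset C^0$. These spaces are preserved by bi-Lipschitz changes
of chart, and so form smooth Banach bundles over $B$. Since $r^*\ge2r$, the
curvature and the gauge action are smooth maps. From now on $d_A^+$ and
$F_A^+$ refer to the metric $g_b$.

Let $\delta_i$ be the adjoint of $d_A$ for the round metric $g_i$. The
operator $1+\delta_id_A:W^{1,r^*}\to W^{-1,r^*}$ is a compact perturbation
of the one for a smooth connection, and is injective. Hence it is
invertible. The usual slice theorem follows, with slices $A+\ker\delta_i$.
We define gauge equivariant operators, smooth in $(b,A)$, by
\[
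P_A=\sum_i\rho_i\,(1+\delta_id_A)^{-1}\delta_i,\qquad
D_A=(P_A,d_A^+):\E^1\to\E^0\oplus\E^+ .
\]

\begin{lemma}\label{L:fredholm}
The operator $D_A$ is Fredholm of complex index
$2c_2(V)-\operatorname{rank}V$.
\end{lemma}

\begin{proof}
Work in one chart. Let $\mathcal K\subset\E^1$ be the kernel of the round
codifferential of a smooth connection. It consists of $W^{1,r}$ forms, and
the map $\E^0\oplus\mathcal K\to\E^1$, $(\phi,a)\mapsto d_A\phi+a$, is
Fredholm. The operators $P_Ad_A-1$ and $d_A^+d_A$ are compact on $\E^0$.
The restriction of $d_A^+$ to $\mathcal K$ is Fredholm: patch the inverses
from Lemma \ref{L:meyers} by a partition of unity, and note that the terms
of order zero are compact. So the composite with $D_A$ is triangular modulo
compact operators, with Fredholm diagonal entries. To find the index,
replace $\mu_b$ by $\theta\mu_b$, let $\theta$ go from $1$ to $0$, and
apply the Atiyah--Singer theorem.
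\end{proof}

\subsection{Compactness}

Let $V$ now be an $SU(3)$ bundle with $c_2=1$, and let $c(A)$ be the second
Chern form of a connection. If $F_A^+=0$, then $c(A)$ is a probability
measure, comparable to the round density $|F_A|^2$.

\begin{lemma}\label{L:compact}
Let $\mu_n\to\mu$ in $L^\infty$, with $|\mu_n|\le\kappa$, and let $A_n$ be
anti-self-dual for $\mu_n$. After passing to a subsequence, either $A_n$
converges modulo gauge, or $c(A_n)$ converges to a Dirac mass.
\end{lemma}

\begin{proof}
In Coulomb gauge relative to a nearby smooth connection, $A_n$ is of class
$W^{1,r}$. On a ball where its energy is small, Uhlenbeck's theorem
\cite{U} gives a round Coulomb gauge $a_n$ with small $W^{1,2}$ norm. For a
cutoff function $\chi$, Lemma \ref{L:meyers} and the equation give
\[
\|\chi a_n\|_{W^{1,r}}\le C\bigl(\|a_n\|_{L^4}\|\chi a_n\|_{L^{r^*}}
+\|a_n\|_{L^r}\bigr).
\]
The first term on the right can be absorbed, since $W^{1,r}\subset
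L^{r^*}$. So $a_n$ is bounded in $W^{1,r}_{\rm loc}$. The same estimate for
$a_n-a_m$, with the extra term $C\|\mu_n-\mu_m\|_\infty$, shows that a
subsequence converges in $W^{1,r}_{\rm loc}$. The transition functions then
subconverge in $W^{1,r^*}$. This gives the first alternative if a weak
limit of $c(A_n)$ has no atoms.

Suppose the limit has an atom of mass $m>0$. It gives arbitrarily small
mass to small annuli of fixed modulus around the atom. The estimates above
are scale invariant and the annuli are simply connected. So on such an
annulus, for large $n$, the local gauges patch to one in which the
connection form and its derivative are small in $L^4$ and $L^2$
respectively. Cutting off there produces a connection over $S^4$ whose
Chern number is as close to $m$ as we like. Thus $m$ is an integer, and
$m=1$.
\end{proof}

\section{The index bundle}\label{S:index}

\subsection{A characteristic class}

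Let $T\to B$ be a map from a finite complex, and $V$ a complex vector
bundle over the pull-back $E_T$. Give $V$ a continuous family of fiberwise
connections. The operators $D_A$ have an index $\ind^+V\in K^0(T)$, which
does not depend on the connections. Reversing the orientation of the fibers
gives $\ind^-V$.

These indices can be computed in $L^2$. To see this, pull $V$ back from a
Grassmannian by a continuous family of Lipschitz maps, so that the
connections and their curvatures are bounded. The proof of Lemma
\ref{L:fredholm} then works with $r$ and $r^*$ both replaced by $2$, and
gives the same numerical index. The inclusions of the original spaces into
the new ones are dense. They therefore induce isomorphisms on kernels and
cokernels, and the two families have the same index.

In the $L^2$ setting, a linear homotopy replaces $P_A$ by
$(1+d_A^*d_A)^{-1}d_A^*$, the adjoint being taken for $g_b$. It follows
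that $\ind^\pm V$ is the index of the family $d_A^*\oplus d_A^\pm$ on
Teleman's domain of $L^2$ forms $a$ with $d_Aa,\,d_A^*a\in L^2$. In
particular, it is independent of all choices.

\begin{proposition}\label{P:A}
There are classes $\A_\pm\in H^{4*}(B)$, with constant term $2$, such that
for all $T$ and $V$
\[
\ch\ind^+V=-\pi_!\bigl((\A_++x)\ch V\bigr),\qquad
\ch\ind^-V=\pi_!\bigl((\A_--x)\ch V\bigr).
\]
They are pulled back from classes in $H^*(B\Gamma)$.
\end{proposition}

\begin{proof}
Choose $X\in K^0(E)\otimes\Q$ with $\ch X=x$. The classes $1$ and $X$ are a
basis of $K^0(E_T)\otimes\Q$ over $K^0(T)\otimes\Q$. The index is natural
in $T$ and linear over $K^0(T)$, so it suffices to check the first formula
on this basis. For the trivial connection, Lemma \ref{L:meyers} shows that
the complex $\E^0\to\E^1\to\E^+$ is exact except for the constants. Hence
$\ind^+1=-1$, as required. Define $\A_+=-\ch\ind^+X$. Its constant term is
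$2$ by Lemma \ref{L:fredholm}. The index commutes with complex conjugation
and $\bar X=X$, so $\A_+$ is supported in degrees divisible by four.

Reversing the orientation changes the signs of $x$ and $\pi_!$, which gives
the second formula. Finally, the definition makes sense for a flat bundle
over any finite complex and is natural, so it defines universal classes.
\end{proof}

\subsection{Relation with the signature}

Put $\mathcal L(\tau)=\sum_k4^{1-k}L_k(\tau)$. We use the index theorem for
Lipschitz families in the following form.

\begin{theorem}[Teleman, Hilsum]\label{T:index}
For a complex vector bundle $V$ over $E$, the family of signature operators
along the fibers, twisted by $V$, has an index in $K^0(B)$ with Chern
character $\pi_!(\mathcal L(\tau)\ch V)$.
\end{theorem}

This is the combination of two results. Teleman's index theorem
\cite{T1,T2,ST} computes the signature class of a closed Lipschitz manifold
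in terms of its topological Pontryagin classes. Hilsum's functoriality
theorem \cite{H1,H2} expresses the signature class of $E$ as the Kasparov
product of the fiberwise class with the signature class of $B$.

The signature operator changes the parity of the degree of a form. It
therefore splits into two blocks, equivalent to $d_A^*\oplus d_A^-$ and to
the adjoint of $d_A^*\oplus d_A^+$. So its index is $\ind^-V-\ind^+V$.
Taking $V=1$ and $V=X$ in Proposition \ref{P:A} and Theorem \ref{T:index},
we obtain
\begin{equation}\label{E:split}
\mathcal L(\tau)=\A_++\A_- .
\end{equation}
The rest of the work is to compute $\A_+$.

\section{The reducible connections}\label{S:red}

\subsection{The moduli space}

Let $\B$ be the space of triples $(b,V,A)$ up to isomorphism, where $V$ is
an $SU(3)$ bundle over $E_b$ with $c_2=1$ and $A$ is a connection on $V$.
We regard $\B$ as a quotient stack, so $H^*(\B)$ is the cohomology of the
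homotopy quotient by the gauge group $\G$. There is a universal bundle
$\mathbb V$ over $\B\times_BE$, and
\[
c_2(\mathbb V)=x+w,\qquad w\in H^4(\B).
\]
Since $V$ is not a sum of line bundles, only two stabilizers occur. Either
$A$ is irreducible, with stabilizer $\Z_3$, or it preserves a splitting
$V=U\oplus U'$ with $U$ irreducible of rank two. In the second case the
stabilizer is the circle $\{\operatorname{diag}(z,z,z^{-2})\}$. Let
$\B_0\subset\B$ be the locus of these reducible connections.

We make two assumptions on $E$ in this section. The first is that it has a
continuous section. The second is that the real determinant line of the
operators $D_A$ on $\ad V$ is orientable over $\B$. Both can be arranged by
pulling back along a map $B'\to B$ of closed connected oriented manifolds
which is injective on cohomology. For the first, represent a nonzero
multiple of $[E]$ by a smooth manifold $B'\to E$. For the second, note that
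$\G$ is connected because $\pi_4SU(3)=0$. So the orientation class is
pulled back from $B$ and vanishes on a double cover.

Next we define the size and the center of a connection. Let
$y_i$ be the fiber coordinate of the $i$-th chart, with values in
$S^4\subset\R^5$. The map $\iota=(\rho_iy_i)_i:E\to\R^m$ embeds each fiber.
Set
\[
\bar\iota(A)=\int_{E_b}\iota\;c(A),\qquad
\lambda(A)=\int_{E_b}|\iota|^2c(A)-|\bar\iota(A)|^2 .
\]
These are smooth functions on $\B$. Embed $E$ in $B\times\R^m$ by
$(\pi,\iota)$, and choose a retraction onto $E$ of a small neighborhood.
Applying it to $(b,\bar\iota(A))$ defines a continuous \emph{center map}
\[
f:\U\to E
\]
on an open set $\U\subset\B$. If the neighborhood is small, $\pi f$ is
homotopic to the projection $\U\to B$.

For an anti-self-dual connection, $\lambda$ is the variance of a
probability measure, so $\bar\iota$ lies within $\sqrt\lambda$ of
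$\iota(E_b)$. Hence there is an $\ep>0$ such that every anti-self-dual
connection with $\lambda\le\ep$ lies in $\U$. This choice is independent of
the metrics. Our moduli space is the zero set in $\U$ of the Fredholm
section
\[
s(A)=(F_A^+,\ \lambda(A)-\ep).
\]
It is compact by Lemma \ref{L:compact}, since a Dirac mass has variance
zero.

\subsection{The circle action}

Let $\hat\U\to\U$ be the circle bundle of the complex determinant line of
$D_A$ acting on $V$. Then $H^*_{S^1}(\hat\U)=H^*(\U)$, and we identify the
equivariant parameter $t$ with the first Chern class of this line.

By Lemma \ref{L:fredholm}, the summands $U$ and $U'$ of a reducible
connection have indices $0$ and $-1$. Its stabilizer therefore acts on the
determinant line with weight two. It follows that $\hat\U$ has finite
isotropy groups, and that the fixed locus of the circle action is the
preimage of $\B_0$.

Over $\B_0$ write $\mathbb V=\mathbb U\oplus\mathbb U'$. Define
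$a\in H^2(\B_0)$ and $v\in H^4(\B_0)$ by
\[
c_1(\mathbb U)=2a,\qquad c_2(\mathbb U)=a^2+x+v .
\]
The class $x+v$ depends only on the projectivization of $\mathbb U$. So $v$
comes from the underlying orbit space of $\B_0$. Let
$C(u)=2\cos\sqrt u$, and use $x^2=\xi$ to write
\[
C(v+x)=C_0(v)+xC_1(v),
\]
where $C_0$ and $C_1$ are power series in $v$ and $\xi$. Then
$\ch\mathbb U=e^aC(v+x)$. By Proposition \ref{P:A},
\begin{equation}\label{E:J}
\ch\ind^+\mathbb U=e^aJ(v),\qquad\text{where}\quad
J(v)=-\A_+C_1(v)-C_0(v).
\end{equation}
The series $J$ has constant term zero and is supported in degrees divisible
by four. Also $\ch\ind^+\mathbb U'=-e^{-2a}$. We conclude that on $\B_0$
\begin{equation}\label{E:classes}
t=2a,\qquad v=w+\tfrac34t^2,\qquad
\ch\ind^+\Hom(\mathbb U',\mathbb U)=e^{3t/2}J(v).
\end{equation}
The second identity is the essential one: it shows that $v$ extends over
the irreducible connections.

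Write $J_k$ for the component of $J$ of degree $2k$, and define its Segre
classes $s_j\in H^*(B)[v]$, of degree $2j$, by
\begin{equation}\label{E:segre}
\sum_{j\ge0}s_j=\exp\Bigl(\sum_{k\ge1}(-1)^k(k-1)!\,J_k\Bigr).
\end{equation}

\subsection{Localization}

The restriction of $s$ to the reducible connections has a compact zero set.
Let $[Z]$ be its rational virtual fundamental class, of dimension
$\dim B+4$. Its construction is included in the proof below.

\begin{proposition}\label{P:loc}
For all $\eta\in H^*(E)$, $i\ge0$ and $j\ge1$,
\[
\int_{[Z]}f^*\eta\;v^i\,s_j=0.
\]
\end{proposition}

\begin{proof}
We first reduce to finite dimensions, as in \cite{CMS}. The model space
$\E^1$ is a closed subspace of $L^{r^*}\times L^r$, so $\B$ has $C^1$
partitions of unity. The fiber of $V$ at the section of $E$ is a continuous
vector bundle over $\B$, on which the stabilizers act faithfully. It can be
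given a $C^1$ structure. Indeed, a right inverse of the evaluation map
realizes it as the image of a norm-continuous field of projections in the
smooth bundle $\E^0$. Approximate this field by a $C^1$ field, and take the
spectral projection near $1$.

The frames of this bundle over $\hat\U$ form a $C^1$ Banach manifold
$\mathcal P$ with an action of $K=U(3)\times S^1$, and
$\hat\U=\mathcal P/U(3)$. The section $s$ lifts to an equivariant Fredholm
section with compact zero set $M$. At a point of $M$ its cokernel is a
finite-dimensional representation of the stabilizer, and so occurs in the
restriction of a complex representation of $K$. Using tubes, cutoff
functions and compactness, we obtain a complex representation $W$ of $K$
and an equivariant $C^1$ bundle map $\sigma$ from $\mathcal P\times W$ to
the target of $s$, which surjects onto the cokernels along $M$.

Near $M\times\{0\}$, the solutions of $s(z)=\sigma(z,\omega)$ form a
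finite-dimensional $C^1$ manifold, which we may smooth equivariantly. Its
quotient by $U(3)$ is an oriented orbifold $Y$ with a circle action. The
coordinate $\omega$ is a section of the orbibundle $W$ over $Y$, with
compact zero set. It pulls the equivariant Thom class back to a compactly
supported class $\Theta$. The fixed locus $Y_0$, with the fixed part $W_0$
of $W$, is a finite-dimensional reduction of the equation on $\B_0$. The
class $[Z]$ is by definition dual in $Y_0$ to the pulled back Thom class of
$W_0$.

For $\alpha\in H^*(\U)$, the integral $\int_Y\alpha\,\Theta$ is a
polynomial in $t$. By the localization formula \cite{AB} it equals
\[
\int_{[Z]}\frac{\alpha}{e(\mathcal N)},
\]
where $\mathcal N$ is the normal bundle of $Y_0$ minus the moving part of
$W$. After shrinking $Y$, this difference is the moving part of the index
of the linearized equation, namely $\ind^+\Hom(\mathbb U',\mathbb U)$. It
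has rank zero, and \eqref{E:classes} gives
\[
e(\mathcal N)^{-1}=\sum_{j\ge0}s_j\,(3t/2)^{-j}.
\]
Take $\alpha=f^*\eta\,(w+\frac34t^2)^i$. On the fixed locus this is
$f^*\eta\;v^i$, which does not involve $t$. The coefficients of the
negative powers of $t$ must vanish, and they are nonzero multiples of the
integrals in the statement.
\end{proof}

\subsection{The degree of the center map}

\begin{proposition}\label{P:degree}
We have $f_*[Z]=d\,[E]$ for some $d\ne0$.
\end{proposition}

\begin{proof}
The space $E$ is a closed connected oriented topological manifold of the
same dimension as $[Z]$. So the equality holds with
$d=\int_{[Z_b]}f^*x$, where $[Z_b]$ is the virtual class of the problem on
a single fiber. Work in a chart and replace $\mu_b$ by $\theta\mu_b$, for
$0\le\theta\le1$. By Lemma \ref{L:compact} the parametrized zero set is
compact, and it lies in $\U$ by the choice of $\ep$. Hence $d$ can be
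computed for the round metric.

For this metric the trace part of the equation has a unique solution modulo
gauge, which is regular. The trace-free part gives the moduli space of
charge one $SU(2)$ instantons. It is regular, and is an open $5$-ball
compactified by the Dirac masses on $S^4$ \cite{AHS,DK}. We may take $\ep$
to be a regular value of $\lambda$ on this ball. The set
$\{\lambda\le\ep\}$, together with the Dirac masses, is then a compact
cobordism from $\{\lambda=\ep\}$ to $S^4$. The map $f$ extends over it and
is the identity on $S^4$. Thus $d=\pm1$, up to the positive factor coming
from the finite isotropy group.
\end{proof}

\section{Flat sphere bundles}

Let $\Phi(q,q')=\sum_k4^{1-k}L_k(q,q',0,\ldots)$. In terms of formal roots
$y$ and $z$,
\[
\Phi(y^2+z^2,\,y^2z^2)=\frac{y}{\tanh(y/2)}\cdot\frac{z}{\tanh(z/2)} .
\]
Define $q_\pm\in H^4(B)$ to be six times the component of $\A_\pm$ of
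degree four. These classes come from $B\Gamma$.

\begin{theorem}\label{T:flat}
For every flat $S^4$-bundle with holonomy in $\Gamma$,
\[
\A_\pm=\tfrac12\Phi(q_\pm,4\xi),\qquad
L(\tau)=\tfrac12\bigl(L(q_+,e^2)+L(q_-,e^2)\bigr).
\]
\end{theorem}

\begin{proof}
The identities are natural, and rational homology is spanned by closed
oriented smooth manifolds. So we may assume that $E\to B$ is as in Section
\ref{S:red}. By Poincar\'e duality, there is an $H^*(B)$-linear map
$P\mapsto\langle P\rangle$ from $H^*(B)[v]$ to $H^*(B)$ such that
\[
\int_B\gamma\,\langle P\rangle=\frac1d\int_{[Z]}f^*x\;\gamma P
\qquad\text{for all }\gamma\in H^*(B).
\]
Proposition \ref{P:degree} says that $\langle1\rangle=1$. Proposition
\ref{P:loc} says that $\langle v^is_j\rangle=0$ for $i\ge0$ and $j\ge1$.

Up to degree four we have $C_0=2-v$, $C_1=-1+v/6$ and $\A_+=2+q_+/6$.
Therefore \eqref{E:J} and \eqref{E:segre} give
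\[
s_2=J_2=\tfrac23(v-v_0),\qquad\text{where}\quad v_0=-q_+/4 .
\]
The relations $\langle v^is_2\rangle=0$ imply that
$\langle P\rangle=P(v_0)$ for every polynomial $P$. The remaining relations
then say that $s_j(v_0)=0$ for all $j\ge1$. By \eqref{E:segre} this means
that $J(v_0)=0$, that is,
\[
\A_+=-C_0(v_0)/C_1(v_0).
\]

To evaluate the quotient, introduce formal roots with $y^2+z^2=-4v$ and
$yz=2x$. Then $v\pm x=-(y\mp z)^2/4$, so that
$C(v\pm x)=2\cosh\bigl((y\mp z)/2\bigr)$. Hence
\[
C_0=2\cosh(y/2)\cosh(z/2),\qquad xC_1=-2\sinh(y/2)\sinh(z/2),
\]
and $-C_0/C_1=\frac12\Phi(-4v,4\xi)$ as power series in $v$ and $\xi$. This
proves the formula for $\A_+$. Reversing the orientation of the fibers
gives the one for $\A_-$. Since $e^2=4\xi$, the formula for $L(\tau)$
follows from \eqref{E:split}.
\end{proof}

\section{Proof of Theorem \ref{T:main}}

We show that every Lipschitz foliation of codimension four is, up to a
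homology equivalence, pulled back from the universal flat sphere bundle.

\subsection{Extending the holonomy}

Let $D\subset S^4$ be a closed round ball. We need two facts about it. The
first is the Lipschitz Schoenflies theorem \cite{LV,GV}: an orientation
preserving bi-Lipschitz embedding of a neighborhood of $D$ into $S^4$
agrees near $D$ with an element of $\Gamma$. The second is Mather's
acyclicity theorem \cite{Ma}, whose proof applies to bi-Lipschitz maps.

\begin{lemma}\label{L:acyclic}
The group $K_D$ of elements of $\Gamma$ that are the identity near $D$ is
acyclic.
\end{lemma}

\begin{proof}
Identify $S^4\setminus D$ with an open Euclidean ball. A finitely generated
subgroup $H\subset K_D$ is supported in a smaller closed ball $D_0$. Choose
a point $c$ of the open ball outside $D_0$. There is a $\psi\in K_D$ which
is a homothety with center $c$ and small ratio on the convex hull of $D_0$
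and $c$. The balls $\psi^nD_0$ are then disjoint and converge to $c$.
Conjugation by a homothety preserves Lipschitz constants, so
\[
\phi(h)=\prod_{n\ge0}\psi^nh\psi^{-n}
\]
defines a homomorphism $H\to K_D$. It satisfies
$\phi(h)=h\cdot\psi\phi(h)\psi^{-1}$. Thus $K_D$ is binate, and binate
groups are acyclic \cite{Be}.
\end{proof}

\subsection{Reduction to sphere bundles}

A \emph{box} is a foliation chart of $N$ together with a product $Q$ of two
open balls whose closure lies in the chart. The transverse coordinate is a
map $\phi_Q$ from a neighborhood of $\bar Q$ to $\R^4\subset S^4$, and
$D_Q=\phi_Q(\bar Q)$ is a round ball. If $\bar Q\subset Q'$, then
$\phi_{Q'}=\gamma_{Q'Q}\,\phi_Q$ near $\bar Q$, for a locally bi-Lipschitz
map $\gamma_{Q'Q}$ defined near $D_Q$. Write $Q<Q'$ if, in addition, this
map is injective near $D_Q$.

The boxes form a poset $\mathcal O$, and those containing a given point are
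directed downwards. Hence $\hocolim_{\mathcal O}Q\to N$ is a weak
equivalence, see \cite[Theorem A.3.1]{Lu}.

Let $\mathcal C$ be the category with the same objects, in which a morphism
$Q\to Q'$, for $Q\le Q'$, is an element of $\Gamma$ agreeing with
$\gamma_{Q'Q}$ near $D_Q$. Such elements exist by the Schoenflies theorem.

\begin{lemma}\label{L:quillen}
The functor $\mathcal C\to\mathcal O$ induces an isomorphism on homology.
\end{lemma}

\begin{proof}
By the homological form of Quillen's Theorem A \cite{Q}, it suffices to
show that for each $Q'$ the full subcategory of $\mathcal C$ on the boxes
$Q\le Q'$ is acyclic. Choose a morphism $g_Q:Q\to Q'$ for each of these.
The assignment $g\mapsto g_{Q_2}\,g\,g_{Q_1}^{-1}$ identifies the morphisms
$Q_1\to Q_2$ with the group $g_{Q_1}K_{D_{Q_1}}g_{Q_1}^{-1}$. These groups
decrease as the box grows. The subcategory is therefore the Grothendieck
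construction of a diagram of groups over the poset $\{Q\le Q'\}$. The
groups are acyclic by Lemma \ref{L:acyclic}, and the poset has a largest
element. The claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
Put $N'=\hocolim_{\mathcal C}Q$. Since boxes are contractible, Lemma
\ref{L:quillen} shows that $N'\to N$ is a homology equivalence. The maps
$\phi_Q$ are natural for the morphisms of $\mathcal C$, so they give a map
\[
N'\longrightarrow\hocolim_{\mathcal C}S^4\longrightarrow
E\Gamma\times_\Gamma S^4 .
\]
It pulls the vertical microbundle $\tau$ back to the pull-back of $\nu$,
because both are defined by the transverse coordinates $\phi_Q$. Now pull
back the identity of Theorem \ref{T:flat}, and use $H^*(N')=H^*(N)$.
\end{proof}

\section{The Pontryagin ring and the homology of $\Gamma$}

\begin{proof}[Proof of Corollary \ref{C:relations}]
The coefficient of $p_k$ in $L_k$ is nonzero. So Theorem \ref{T:main} can
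be solved recursively for the $p_k$, as polynomials in $q_+$, $q_-$ and
$e^2$. This proves the first statement.

In degree four the theorem gives $q_\pm=p_1\pm\beta$ for some
$\beta\in H^4(N)$. Since $45L_2=7p_2-p_1^2$, in degree eight it gives
\[
\beta^2=7(e^2-p_2).
\]
The right side of the formula in Theorem \ref{T:main} is even in $\beta$.
So each $p_k$ is a universal polynomial in $p_1$, $\beta^2$ and $e^2$, and
hence in $p_1$, $p_2$ and $e^2$. On setting $\beta^2=0$ the formula becomes
$L(\nu)=L(p_1,e^2)$, whose solution has $p_k=0$ for $k\ge3$. So for
$k\ge3$ the polynomial is divisible by $e^2-p_2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:groups}]
Let $H=\Homeo^+(S^4)$. The Mather--Thurston theorem \cite{McD} and Kister's
theorem show that the vertical microbundle defines a homology equivalence
from $EH\times_HS^4$ to $BSTop(4)$. By \cite{GRW}, the classes $p_k$ are
algebraically independent in $H^*(EH\times_HS^4)$.

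By Theorem \ref{T:flat} and the preceding proof, their restrictions to
$E\Gamma\times_\Gamma S^4$ lie in a ring with three generators. So some
nonzero homogeneous polynomial $R$ in $p_1,\ldots,p_4$ restricts to zero.
For each $n\ge0$ write
\[
p_1^nR=\alpha_n+\alpha_n'x,\qquad \alpha_n,\alpha_n'\in H^*(BH).
\]
At least one of $\alpha_n$ and $\alpha_n'$ is nonzero, and both restrict to
zero in $H^*(B\Gamma)$. Their degrees tend to infinity with $n$. Hence
$H^*(BH)\to H^*(B\Gamma)$ has a kernel in infinitely many degrees, and
dualizing completes the proof.
\end{proof}

\end{document}
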